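\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[equation]{Remark}
\newtheorem*{conv}{Notation and Conventions}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mat bf{1}}
\renewcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
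\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}

\title{Ring structures on Moore spectra and DGAs with polynomial homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mod $4$ Moore spectrum is an associative ring spectrum. More generally, the quotient of an $\bE_2$-ring by the square of any homogeneous element is an $\bE_1$-algebra. It follows that $\sph/m$ is a ring spectrum exactly when no prime divides $m$ only once. These are also exactly the $m$ for which formality and topological formality agree for DGAs with homology $\Z/m[x]$, with $|x|>0$ even.

At odd primes we show that $\sph/p^q$ is an $\bE_{2q-2}$-ring for $q\leq p-2$, which doubles the known amount of commutativity. Finally, we determine which DGAs with homology $\fp[x]$, with $|x|>0$ even, admit commutative structures. This proves a conjecture of Bay{\i}nd{\i}r and Land.
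\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the existence of coherent multiplications on quotients, the basic example being the Moore spectrum $\sph/m$. We come to it from the classification of differential graded algebras (DGAs) with polynomial homology, a problem raised by Dwyer, Greenlees, and Iyengar \cite{DGI} and taken up by Bay{\i}nd{\i}r and Land \cite{BL}.

Dugger and Shipley \cite{DS} discovered that two DGAs can be equivalent as ring spectra without being quasi-isomorphic. A DGA is \emph{formal} if it is quasi-isomorphic to its homology, and \emph{topologically formal} if it is equivalent to its homology as a ring spectrum. For DGAs with homology $\Z/m[x]$ and $|x|>0$ even, Bay{\i}nd{\i}r and Land show that the two notions differ when $m$ is prime, and that they agree whenever $\sph/m$ is a ring spectrum. This decides the matter for every prime power except $m=4$, where the existence of a ring structure on $\sph/m$ was an open problem. We construct one.

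\subsection{Previous results}
It is classical that $\sph/2$ has no unital multiplication, and that $\sph/p$ is an $\mathbb{A}_{p-1}$-algebra but not an $\mathbb{A}_p$-algebra. For a long time no Moore spectrum $\sph/m$ with $m>1$ was known to be a ring spectrum. This changed with the following result \cite{Bur}.

\begin{theo}[Burklund]\label{thm:burklund}
The spectrum $\sph/2^q$ admits an $\bE_n$-algebra structure for $q\geq \frac32(n+1)$. For odd $p$, the spectrum $\sph/p^q$ admits one for $q\geq n+1$.
\end{theo}

In particular, $\sph/8$ and $\sph/p^2$, for $p$ odd, are ring spectra. Burklund also proves that a quotient $\one/v^2$ is an $\bE_1$-algebra \emph{provided that} $\one/v$ has a unital multiplication. This hypothesis fails for $v=2$. The spectrum $\sph/4$ is homotopy associative but not homotopy commutative \cite{Oka}. It was known to be an $\mathbb{A}_4$-algebra \cite{Bha}, and Willumsgaard \cite{Wil} recently showed that it is an $\mathbb{A}_5$-algebra.

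On the side of DGAs, \cite{BL} constructs a sequence $S_2^m\to S_4^m\to\cdots$ with colimit $\Z/m$, where $S^m_{2N}$ has homology $\Z/m[x_{2N}]$. It is shown there that $S^p_{2p-2}$ admits an $\bE_\infty$-structure, and that $S^p_{2N}$ admits no $\bE_2$-structure unless $N+1$ is a power of $p$. The authors conjecture that $S^p_{2p^l-2}$ is an $\bE_\infty$-DGA for all $l$ \cite[\S 7.1]{BL}.

\subsection{Results on quotients}
Our main theorem needs no hypothesis on $\one/v$.

\begin{introthm}[Squares]\label{ThmA}
Let $\cC$ be a presentably monoidal stable $\infty$-category and let $v\colon\Sigma^d\one\to\one$ be any map. Then $\one/v^2$ admits the structure of an $\bE_1$-algebra in $\cC$. In particular:
\begin{enumerate}
\item The Moore spectrum $\sph/4$ is an $\bE_1$-ring.
\item For every $\bE_2$-ring $S$ and every homogeneous $v\in\pi_*S$, the quotient $S/v^2$ is an $\bE_1$-$S$-algebra.
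\end{enumerate}
\end{introthm}

For example, the cones on $\eta^2$, $\nu^2$ and $\sigma^2$ are ring spectra. Taking $\cC$ to be a category of bimodules gives a purely associative statement: if $A$ is a ring spectrum and $v$ is a class in its topological Hochschild cohomology, then $A\to A/v^2$ is a map of ring spectra. The theorem is sharp in two ways. The example $\sph/2$ shows that $v^2$ cannot be replaced by $v$, and the example $\sph/4$ shows that $\bE_1$ cannot be replaced by $\bE_2$.

Together with Theorem~\ref{thm:burklund}, this settles the associativity of all Moore spectra $\sph/m$. Call $m>1$ \emph{squarefull} if $p^2\mid m$ for every prime $p\mid m$.

\begin{introcor}\label{CorB}
The spectrum $\sph/m$ admits an $\bE_1$-ring structure if and only if $m$ is squarefull.
\end{introcor}

At odd primes, the same point of view gives more commutativity than was known.

\begin{introthm}[Higher commutativity]\label{ThmC}
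Let $p$ be an odd prime, let $S$ be a $p$-local $\bE_\infty$-ring, and let $v\in\pi_*S$ have even degree. Then $S/v^q$ admits an $\bE_n$-$S$-algebra structure for every even $n>0$ with
\[ n\leq 2q-\frac{2(q+1)}{p}-\frac{2q}{p^2}. \]
In particular, $\sph/p^q$ is an $\bE_{2q-2}$-ring for $2\leq q\leq p-2$, and $\sph/p^2$ is an $\bE_2$-ring for $p\geq5$.
\end{introthm}

This improves on Theorem~\ref{thm:burklund} for all $p\geq5$ and $q\geq2$, and for $p=3$ when $q$ is large. Hahn's sharpness result at height one \cite{Hahn} excludes an $\bE_{2q}$-structure on $\sph/p^q$. For $q\leq p-2$ this leaves only the case of $\bE_{2q-1}$, which we do not decide.

\subsection{Proof ingredients}
It suffices to prove Theorem~\ref{ThmA} for the free $\bE_2$-ring $R$ on $v$. This ring is graded by weight, and for $|v|=0$ its piece of weight $w$ is the suspension spectrum of the classifying space of the braid group on $w$ strands. Arnold \cite{Arn} observed that the braid groups on $2k$ and $2k+1$ strands have the same homology. In other words, $R/v$ vanishes in odd weights. It follows that the three modules
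\[ R/v^2,\qquad R/v,\qquad \End_R(R/v) \]
agree in even weights. The first has its cells in even weights and the last is an algebra, so $R/v^2$ is the even-weight cellular approximation of an algebra. Since cellular approximation is lax monoidal, $R/v^2$ is itself an algebra. No obstruction theory is needed.

For Theorem~\ref{ThmC} we follow Burklund's strategy of moving the problem to a category in which the obstruction groups vanish. He uses deformations built from Adams towers. We use graded modules over the free $\bE_\infty$-ring on $v$, and the cellular techniques of Galatius, Kupers, and Randal-Williams \cite{GKRW}. The gain comes from two facts about odd primes. The symmetric groups are homologically stable with slope close to $2$, and the homology of configuration spaces with sign coefficients vanishes in a range.

\subsection{Applications to topological formality}
The comparison of formality and topological formality begun in \cite{BL} can now be completed.

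\begin{introcor}\label{CorD}
Let $m>1$ and $n>0$. Every topologically formal DGA with homology $\Z/m[x_{2n}]$ is formal if and only if $m$ is squarefull. For squarefull $m$, in particular for $m=4$, infinitely many pairwise inequivalent ring spectra underlie DGAs with this homology.
\end{introcor}

\subsection{Commutative DGAs with polynomial homology}
Our last result concerns commutativity over $\Z$. Its proof is independent of the preceding theorems.

\begin{introthm}[Commutative DGAs]\label{ThmE}
Let $p$ be any prime and $n>0$. For a DGA $A$ with homology $\fp[x_{2n}]$, the following are equivalent.
\begin{enumerate}
\item $A$ admits the structure of an $\bE_\infty$-DGA.
\item $A$ admits the structure of an $\bE_2$-DGA.
\item $A$ is formal, or the least $i$ for which $\tau_{\leq i}A$ is not formal has the form $2p^l-2$.
\end{enumerate}
Moreover, $S^m_{2N}$ is an $\bE_\infty$-DGA if $m$ is a prime and $N+1$ is a power of $m$. In all other cases it is not an $\bE_2$-DGA.
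\end{introthm}

In particular, the conjecture of Bay{\i}nd{\i}r and Land holds. The $\bE_\infty$-structures come from the Tate cohomology of the torsion in Lubin--Tate formal groups of height $l$. For $l=1$ this is in line with the equivalence $S^p_{2p-2}\simeq\tau_{\geq0}\Z_{(p)}^{t\Sigma_p}$ of \cite{BL}.

\begin{conv}
\begin{enumerate}
\item We work with $\infty$-categories \cite{HA}. A ring spectrum is an $\bE_1$-ring, and an $\bE_k$-DGA is an $\bE_k$-$\Z$-algebra. The homology of a DGA $A$ is written $\pi_*A$.
\item We write $\one/x$ for the cofibre of a map $x\colon\Sigma^d\one\to\one$. The algebra structures we construct on it have the canonical map $\one\to\one/x$ as their unit.
\item A graded spectrum is a sequence $X=(X_w)_{w\in\Z}$, and $w$ is called the \emph{weight}. We use the Day convolution, and put $X(j)_w=X_{w-j}$. The word \emph{degree} always refers to homotopical or homological degree.
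\item $\Conf_r(\R^n)$ denotes the ordered configuration space.
\end{enumerate}
\end{conv}

\section{Quotients by squares}\label{sec:squares}

The goal of this section is Theorem~\ref{ThmA}. We first treat graded rings that satisfy a parity condition (\S\ref{sec:even}), and then verify the condition in the universal case (\S\ref{sec:free}).

\subsection{The even part of a graded module}\label{sec:even}
Let $R$ be an $\bE_2$-algebra in graded spectra, and let $\cM$ be the $\infty$-category of graded left $R$-modules. It is presentably monoidal with unit $R$. The free module functor is monoidal, and so is base change along a map of $\bE_2$-algebras \cite[\S 4.8.5, \S 5.1.2]{HA}. In particular,
\[ R(i)\otimes R(j)\simeq R(i+j)\qquad\text{and}\qquad X_w\simeq\map_{\cM}(R(w),X). \]

Let $\cM^{\ev}\subset\cM$ be the smallest full subcategory that contains $R(w)$ for all even $w$ and is closed under shifts and colimits. Its objects need not vanish in odd weights. Write $\Gamma\colon\cM\to\cM^{\ev}$ for the right adjoint of the inclusion.

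\begin{lemm}\label{lem:gamma}
\begin{enumerate}
\item The subcategory $\cM^{\ev}$ is monoidal. If $E$ is an algebra in $\cM$, then $\Gamma E\to E$ is a map of algebras, and the unit of $\Gamma E$ is obtained by applying $\Gamma$ to the unit of $E$.
\item If a map in $\cM$ is an equivalence in all even weights, then $\Gamma$ sends it to an equivalence.
\end{enumerate}
\end{lemm}

\begin{proof}
The generators of $\cM^{\ev}$ include the unit and are closed under tensor products. The tensor product preserves colimits in each variable, so $\cM^{\ev}$ is a monoidal subcategory. The right adjoint of a monoidal functor is lax monoidal, and the adjunction lifts to algebras \cite[\S 7.3.2]{HA}. This proves (1).

For even $w$ we have $\map(R(w),\Gamma X)\simeq X_w$. The functors $\map(R(w),-)$ with $w$ even detect equivalences in $\cM^{\ev}$, which proves (2).
\end{proof}

Let $v\in\pi_d(R_1)$. We regard it as a map $\Sigma^dR(1)\to R$ in $\cM$.

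\begin{prop}\label{prop:parity}
Assume that $R/v$ vanishes in all odd weights. Then $R/v^2$ admits the structure of an algebra in $\cM^{\ev}$, and $R/v$ is a left module over it.
\end{prop}

\begin{proof}
Put $M=R/v$. Let $E$ be the endomorphism object of $M$ in $\cM$, so that
\[ \map(X,E)\simeq\map(X\otimes M,M)\qquad\text{for } X\in\cM. \]
Then $E$ is an algebra and $M$ is a left $E$-module \cite[\S 4.7.1]{HA}.

Restriction along $R\to M$ defines a map $E\to M$, which carries the unit of $E$ to the canonical map $R\to M$. The cofibre of $R\to M$ is $\Sigma^{d+1}R(1)$. Hence the fibre of $E\to M$ in weight $w$ is
\[ \map\bigl(R(w)\otimes\Sigma^{d+1}R(1),M\bigr)\simeq\Sigma^{-d-1}M_{w+1}. \]
This vanishes when $w$ is even.

On the other hand, the factorization $v^2=v\circ v$ gives a cofibre sequence
\[ \Sigma^dM(1)\longrightarrow R/v^2\longrightarrow M, \]
in which the second map is a map under $R$. The first term is $\Sigma^dM_{w-1}$ in weight $w$, so it also vanishes when $w$ is even.

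Thus both maps in $E\to M\leftarrow R/v^2$ are maps under $R$, and both are equivalences in even weights. Moreover $R/v^2$ lies in $\cM^{\ev}$, being the cofibre of a map $\Sigma^{2d}R(2)\to R$. Lemma~\ref{lem:gamma}(2) therefore gives equivalences under $R$
\[ \Gamma E\simeq\Gamma M\simeq\Gamma(R/v^2)\simeq R/v^2. \]
By Lemma~\ref{lem:gamma}(1), the left side is an algebra, and it acts on $M$ through $\Gamma E\to E$.
\end{proof}

\subsection{The free $\bE_2$-ring}\label{sec:free}
Now let $R$ be the free $\bE_2$-algebra in graded spectra on a class $v$ of degree $d$ and weight $1$. Thus
\[ R_w\simeq\Conf_w(\R^2)_+\otimes_{\Sigma_w}(\sph^d)^{\otimes w}\qquad\text{for }w\geq0, \]
and $R_w=0$ for $w<0$. The following lemma is a form of Arnold's repetition theorem \cite{Arn}.

\begin{lemm}\label{lem:arnold}
Let $w$ be odd. If $d$ is even, then $(R/v)_w=0$. If $d$ is odd, then $(R/v)_w$ vanishes after localization at $2$.
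\end{lemm}

\begin{proof}
The spectrum $(R/v)_w$ is finite, so it suffices to check mod $p$ homology at the relevant primes. We use F.~Cohen's computation of the homology of free $\bE_2$-algebras \cite[Part III]{CLM}. Up to a shift in degree it depends only on the parity of $d$, by the Thom isomorphism. Write $\xi$ for the top Dyer--Lashof operation, which multiplies weight by $p$.

For $p=2$ and any $d$, the ring $H_*(R;\mathbb{F}_2)$ is polynomial on $v,\xi v,\xi^2v,\dots$, of weights $1,2,4,\dots$. For $p$ odd and $d$ even, the ring $H_*(R;\fp)$ is the free graded commutative algebra on
\[ v,\qquad \xi^i[v,v]\ \ (i\geq0),\qquad \beta\xi^i[v,v]\ \ (i\geq1). \]
Here the classes other than $v$ have weights $2p^i$.

In both cases $v$ is a polynomial generator and all other generators have even weight. Hence $H_*(R/v;\fp)\cong H_*(R;\fp)/v$ is concentrated in even weights.
\end{proof}

\begin{prop}\label{prop:universal}
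For every $d$, the module $R/v^2$ admits the structure of an algebra in $\cM$.
\end{prop}

\begin{proof}
For even $d$, combine Lemma~\ref{lem:arnold} and Proposition~\ref{prop:parity}.

Let $d$ be odd and put $B=R/v^2$. The same two results, applied to $R_{(2)}$, make $B_{(2)}$ an algebra. Since $\pi_*R$ is graded commutative, we have $2v^2=0$. Hence $B[\frac12]$ is equivalent under $R$ to the base change to $R[\frac12]$ of the trivial square-zero extension $\sph\oplus\Sigma^{2d+1}\sph(2)$. So $B[\frac12]$ is an algebra as well. Both algebras lie in $\cM^{\ev}$, and it remains to glue them.

The rational homology of $R$ is exterior on $v$, so $R_w\otimes\Q=0$ for $w\geq2$. Therefore the free module functor is a monoidal equivalence from graded $\Q$-modules concentrated in even weights onto the rational objects of $\cM^{\ev}$. Under this equivalence $B_\Q$ corresponds to $\Q\oplus\Sigma^{2d+1}\Q(2)$. For weight reasons, that object has a unique algebra structure with the given unit. So the identity of $B_\Q$ refines to an equivalence between the rationalizations of our two algebras, and
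\[ B\simeq B_{(2)}\times_{B_\Q}B[\tfrac12] \]
is a pullback of algebras.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Let $S$ be an $\bE_2$-ring and $v\in\pi_dS$. Forgetting the grading of $R$ gives the free $\bE_2$-ring on a class of degree $d$. So $v$ determines a map of $\bE_2$-rings $\bigoplus_wR_w\to S$. Forgetting the grading and extending scalars along this map is an exact monoidal functor from $\cM$ to left $S$-modules. It sends $R/v^2$ to $S/v^2$. By Proposition~\ref{prop:universal}, $S/v^2$ is therefore an $\bE_1$-$S$-algebra. This proves (2), and (1) is the case $S=\sph$, $v=2$.

For general $\cC$, the endomorphism spectrum $S$ of $\one$ is an $\bE_2$-ring. There is a colimit-preserving monoidal functor from $S$-modules to $\cC$ that induces the identity on endomorphisms of the unit \cite[\S 4.8.5]{HA}. It sends $S/v^2$ to $\one/v^2$.
\end{proof}

\begin{rema}
For even $d$ the construction involves no choices. It is natural in the pair $(S,v)$, and it makes $S/v$ a module over $S/v^2$. In particular, $\sph/2$ is a module over the ring spectrum $\sph/4$.
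\end{rema}

\section{Higher commutativity at odd primes}\label{sec:odd}

In this section we prove Theorem~\ref{ThmC}. Throughout, $p$ is an odd prime and all spectra, including $\sph$, are $p$-local. We first give a vanishing criterion for the existence of $\bE_n$-structures, and then verify it for the free $\bE_\infty$-ring.

\subsection{Attaching cells}
Call an $\bE_n$-algebra $A$ in graded spectra \emph{connected} if $A_0=\sph$ and $A_w=0$ for $w<0$. Projection onto weight $0$ is then an augmentation. Let $\Ind(A)$ denote the graded spectrum of derived $\bE_n$-indecomposables. The functor $\Ind$ preserves colimits, and it sends the free algebra on $V$ to $V$.

\begin{lemm}\label{lem:ind}
\begin{enumerate}
\item Let $A\to A'$ be a map of connected $\bE_n$-algebras that is an equivalence in weights less than $w$, where $w>0$. Then $A_w\to A'_w$ and $\Ind(A)_w\to\Ind(A')_w$ have equivalent fibres.
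\item Let $\Lambda=\sph\oplus\Sigma^a\sph(q)$ be the trivial square-zero extension, where $q\geq1$. For $r\geq1$, the spectrum $\Ind(\Lambda)_{qr}$ is finite, and its dual is
\[ \Sigma^n\Conf_r(\R^n)_+\otimes_{\Sigma_r}(\sph^{-n-a})^{\otimes r}. \]
\end{enumerate}
\end{lemm}

\begin{proof}
Let $I$ and $I'$ be the augmentation ideals, and let $T$ be the monad for nonunital $\bE_n$-algebras. Then $\Ind(A)$ is the realization of the simplicial object $T^\bullet I$. Each $T^kI$ is the sum of $I$ and of terms involving at least two tensor factors of $I$. In weight $w$, these terms depend only on the part of $I$ in weights less than $w$. So the fibre of $(T^\bullet I)_w\to(T^\bullet I')_w$ is constant, with value the fibre of $I_w\to I'_w$. This proves (1).

For $A=\Lambda$, the same simplicial object identifies $\Ind(\Lambda)_{qr}$ with the homotopy orbits of $\Sigma_r$ on $\mathrm{Bar}(\bE_n)(r)\otimes(\sph^a)^{\otimes r}$, where $\mathrm{Bar}$ is the operadic bar construction. By Koszul self-duality of $\bE_n$ \cite{CS}, the dual of $\mathrm{Bar}(\bE_n)(r)$ is $\Sigma_r$-equivariantly equivalent to $\Sigma^n\Conf_r(\R^n)_+\otimes(\sph^{-n})^{\otimes r}$. The configuration space has the homotopy type of a finite free $\Sigma_r$-complex, so taking orbits commutes with duality. This proves (2).
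\end{proof}

The next statement is a graded variant of the obstruction theory in \cite[\S 2]{Bur}. We include a proof.

\begin{prop}\label{prop:obstruction}
Let $R$ be a connected graded $\bE_\infty$-ring and let $x\in\pi_{a-1}(R_q)$ with $q\geq1$. Put $\Lambda=\sph\oplus\Sigma^a\sph(q)$. Assume that for each $r\geq2$, every map
\[ \Sigma^{-2}\Ind(\Lambda)_{qr}\longrightarrow(R/x)_{qr} \]
is null. Then $R/x$ admits the structure of a graded $\bE_n$-$R$-algebra.
\end{prop}

\begin{proof}
For a non-negatively graded $R$-module $X$, write $\overline X=\sph\otimes_RX$. The bar construction gives the following form of Nakayama's lemma.
\begin{itemize}
\item[$(*)$] If $\overline X$ vanishes in weights less than $w$, then so does $X$, and $X_w\simeq\overline X_w$.
\end{itemize}
Note that $\overline{R/x}\simeq\Lambda$.

Let $B$ be a connected $\bE_n$-$R$-algebra and let $g\colon V\to B_w$ be a map of spectra, with $w>0$. \emph{Attaching a cell} along $g$ means forming the pushout of $R\leftarrow F\to B$, where $F$ is the free $\bE_n$-$R$-algebra on $R\otimes V(w)$. This leaves weights less than $w$ unchanged, and it replaces $B_w$ by the cofibre of $g$; see \cite{GKRW}.

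We construct $\bE_n$-$R$-algebras $B^1\to B^2\to\cdots$ with compatible unital module maps $R/x\to B^r$, such that:
\begin{itemize}
\item[(i)] $B^r$ is obtained from $R$ by attaching cells in weights $q,2q,\dots,rq$;
\item[(ii)] $R/x\to B^r$ is an equivalence in weights less than $(r+1)q$.
\end{itemize}
The colimit is then the required algebra.

Let $B^1$ be obtained from $R$ by attaching a cell along $x$. The resulting nullhomotopy of $x$ gives a map $R/x\to B^1$. The algebra $\overline{B^1}$ is free on $\Sigma^a\sph(q)$, so (ii) follows from $(*)$.

Suppose that $B=B^{r-1}$ has been constructed, and put $w=qr$. Let $C$ be the cofibre of $(R/x)_w\to B_w$. By $(*)$ we have $C\simeq\overline B_w$. Truncation in weight gives an $\bE_n$-map from $\overline B$ to an algebra concentrated in weights $0$ and $q$, which is necessarily the trivial square-zero extension $\Lambda$. This map is an equivalence in weights less than $w$, and its fibre in weight $w$ is $C$. By (i), $\Ind(\overline B)_w=0$. Lemma~\ref{lem:ind}(1) now gives
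\[ C\simeq\Sigma^{-1}\Ind(\Lambda)_w. \]

By assumption, the boundary map $\Sigma^{-1}C\to(R/x)_w$ is null. So $B_w\to C$ has a section. Let $B^r$ be obtained from $B$ by attaching a cell along this section. Then $R/x\to B^r$ is an equivalence in weights at most $w$. By (i), the algebra $\overline{B^r}$ is concentrated in weights divisible by $q$, and the same is true of $\overline{R/x}$. Applying $(*)$ to the cofibre of $R/x\to B^r$ gives (ii).
\end{proof}

\subsection{Two estimates}
Consider a free algebra on a class $\iota$ of weight $1$. The \emph{reduced degree} of a homology class $y$ of weight $w$ is $|y|-w|\iota|$. We use the computations of \cite[Parts I and III]{CLM} in two cases:
\begin{itemize}
\item free $\bE_\infty$-algebras;
\item free $\bE_n$-algebras with $n$ even and $|\iota|$ odd, for which the Browder bracket $[\iota,\iota]$ vanishes.
\end{itemize}
In both cases the mod $p$ homology is a free graded commutative algebra. Its generators are $\iota$ and certain classes obtained from $\iota$ by iterating operations $y\mapsto\beta^\epsilon Q^sy$, with $2s>|y|$ and $\epsilon\in\{0,1\}$. For $\bE_n$-algebras we count the top operations among these. Such an operation multiplies weight by $p$, and
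\[ |\beta^\epsilon Q^sy|=|y|+2s(p-1)-\epsilon\geq p|y|+p-2. \]
Consequently:
\begin{equation}\label{eq:growth}
\text{if $y$ has reduced degree $b$, then $\beta^\epsilon Q^sy$ has reduced degree at least $pb+p-2$.}
\end{equation}

Let $R$ be the free graded $\bE_\infty$-ring on a class $v$ of even degree $d$ and weight $1$. Put
\[ \lambda=2-\frac2p-\frac2{p^2}. \]

\begin{lemm}\label{lem:target}
We have $\pi_i(R/v^q)_w=0$ for $i\leq dw+\lambda(w-q+1)-1$.
\end{lemm}

\begin{proof}
The class $v$ is a polynomial generator of $H_*(R;\fp)$. So $H_*(R/v;\fp)$ has a basis of monomials in the remaining generators.

Exactly one generator of weight $p$ has reduced degree $2p-3=\lambda p-1+\frac2p$. It has odd degree, so it occurs at most once in a monomial. All other generators of weight $p$ have reduced degree at least $2p-2>\lambda p$. By \eqref{eq:growth}, the generators of weight $p^2$ have reduced degree at least $p(2p-3)+p-2=\lambda p^2$. Inductively, those of weight $p^k$ have reduced degree at least $\lambda p^k$ for all $k\geq2$.

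It follows that every monomial of weight $w$ has reduced degree greater than $\lambda w-1$. The spectrum $(R/v)_w$ is bounded below and of finite type, so $\pi_i(R/v)_w=0$ for $i\leq dw+\lambda w-1$. Finally, $R/v^q$ has a finite filtration with layers $\Sigma^{dj}(R/v)(j)$ for $0\leq j<q$.
\end{proof}

\begin{lemm}\label{lem:source}
Let $n$ be even, let $\Lambda=\sph\oplus\Sigma^{dq+1}\sph(q)$, and let $r\geq2$. Then $\Sigma^{-2}\Ind(\Lambda)_{qr}$ has a finite cell structure whose cells have dimension at most
\[ dqr+\Bigl(n+\frac2p\Bigr)(r-1)-1. \]
\end{lemm}

\begin{proof}
By Lemma~\ref{lem:ind}(2), the dual of $\Ind(\Lambda)_{qr}$ is the $n$-fold suspension of the weight $r$ part of the free $\bE_n$-algebra on a class $\iota$ of degree $-n-dq-1$. This degree is odd, so $\iota$ is an exterior generator. Every other generator has a weight $w$ divisible by $p$, and has reduced degree at least $(p-2)w/p$ by \eqref{eq:growth}.

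Hence the weight $r$ homology vanishes unless $r=pk+\epsilon$ with $\epsilon\in\{0,1\}$. In that case it lies in reduced degrees $b\geq(p-2)k$. A class of reduced degree $b$ contributes to the homology of $\Sigma^{-2}\Ind(\Lambda)_{qr}$ in degree
\[ r(n+dq+1)-n-b-2=dqr+n(r-1)+(r-b-2). \]
For both values of $\epsilon$ we have $r-b-2\leq2k+\epsilon-2\leq\frac2p(r-1)-1$. A finite $p$-local spectrum has a cell structure with one cell for each basis element of its mod $p$ homology, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
The hypothesis on $n$ says that $n+\frac2p\leq\lambda q$. Let $r\geq2$. By Lemma~\ref{lem:source}, the cells of $\Sigma^{-2}\Ind(\Lambda)_{qr}$ have dimension at most $dqr+\lambda q(r-1)-1$. By Lemma~\ref{lem:target}, the homotopy groups of $(R/v^q)_{qr}$ vanish in these degrees. So Proposition~\ref{prop:obstruction} applies to $x=v^q$, and $R/v^q$ is an $\bE_n$-$R$-algebra. Now forget the grading and extend scalars along the $\bE_\infty$-map $\bigoplus_wR_w\to S$ classified by $v$.

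If $q\leq p-2$, then $\frac{q+1}p+\frac q{p^2}\leq\frac{p^2-2}{p^2}<1$. Hence $n=2q-2$ satisfies the hypothesis.
\end{proof}

\section{Moore spectra and topological formality}

Here we deduce Corollaries~\ref{CorB} and~\ref{CorD}. We use the following results of Bay{\i}nd{\i}r and Land \cite[Theorems A and C, \S 2.3, \S 2.5]{BL}, in which $n>0$.
\begin{itemize}
\item[(a)] A DGA with homology $\Z/m[x_{2n}]$, or a truncation $\Z/m[x_{2n}]/x_{2n}^k$, is formal if it receives a DGA map from $\Z/m$.
\item[(b)] For each $l\geq1$ there is a DGA $A^m_l=S^m_{2nl}[\sqrt[l]{x_{2nl}}]$ with homology $\Z/m[x_{2n}]$, such that $\tau_{\leq i}A^m_l$ is formal exactly when $i<2nl$.
\item[(c)] If $p$ is prime and $nl\geq p-1$, then $A^p_l$ is topologically formal.
\end{itemize}

\begin{proof}[Proof of Corollaries~\ref{CorB} and~\ref{CorD}]
Fix $n>0$ and consider the following statements.
\begin{enumerate}
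\item $m$ is squarefull.
\item $\sph/m$ admits an $\bE_1$-ring structure.
\item Every topologically formal DGA with homology $\Z/m[x_{2n}]$ is formal.
\end{enumerate}

Assume (1). The spectrum $\sph/m$ is a product of spectra $\sph/p^s$ with $s\geq2$. Each factor is a ring spectrum, by Theorem~\ref{ThmA} if $s=2$ and by Theorem~\ref{thm:burklund} if $s\geq3$. This gives (2).

The implication from (2) to (3) is the argument of \cite[\S 3.2]{BL}. The DGA $\Z\otimes\sph/m$ is the discrete ring $\Z/m$. If $A$ is topologically formal, there are maps of ring spectra $\sph/m\to\Z/m\to A$. The composite is adjoint to a DGA map $\Z/m\to A$, so $A$ is formal by (a).

Suppose that (1) fails, so that $m=pm'$ with $p\nmid m'$. For $nl\geq p-1$, the product $A^p_l\times\Z/m'[x_{2n}]$ has homology $\Z/m[x_{2n}]$ and is topologically formal by (c). It is not formal, because its localization at $p$ is $A^p_l$. So (3) fails, and the three statements are equivalent.

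Finally, let $m$ be squarefull. The argument for (3) also applies to truncated polynomial homology. By (b), $\tau_{\leq i}A_l^m$ is therefore topologically formal exactly when $i<2nl$. Hence the $A^m_l$ are pairwise inequivalent as ring spectra.
\end{proof}

\section{Commutative DGAs with polynomial homology}

In this section we prove Theorem~\ref{ThmE}, and $p$ is any prime. We give explicit models for the DGAs $S^m_{2N}$ and derive the obstruction to commutativity from them. We then prove a recognition principle and apply it to Tate cohomology. Encoding multiplicative structures by power series is in the spirit of Lazarev's work on Moore algebras \cite{Laz}.

\subsection{Explicit models and an obstruction}
The DGA $S^m_2$ is obtained from $\Z$ by attaching a cell that kills $m$. The DGA $S^m_{2N+2}$ is obtained from $S^m_{2N}$ by attaching a cell that kills a generator of $\pi_{2N}$. We use the following facts from \cite[\S\S 2.2--2.4]{BL}.
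\begin{itemize}
\item[(S1)] The homology of $S^m_{2N}$ is $\Z/m[x_{2N}]$.
\item[(S2)] Any two maps from $S^m_{2N}$ to a DGA with even homology are homotopic.
\item[(S3)] Let $A$ have homology $\fp[x_{2n}]$. There is a map $S^p_{2N}\to A$ that is nonzero on $\pi_{2N}$ if and only if $2N$ is the least degree in which the truncation of $A$ is not formal.
\end{itemize}
If $A$ is not formal, such an $N$ exists. Otherwise the map $S^p_2\to A$ would extend to $\operatorname{colim}_NS^p_{2N}=\fp$, and $A$ would be formal by \cite[Theorem A]{BL}.

Let $t$ be a central variable of degree $-2$. Consider the free algebra $\Z\langle a_1,\dots,a_N\rangle$ with $|a_i|=2i-1$, and put $a(t)=\sum_ia_it^i$. Define a differential by
\begin{equation}\label{eq:model}
\partial a(t)=mt+a(t)^2\pmod{t^{N+1}}.
\end{equation}
The coefficient $y_N=\sum_{i+j=N+1}a_ia_j$ of $t^{N+1}$ in $a(t)^2$ is a cycle of degree $2N$.

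\begin{lemm}\label{lem:model}
This DGA is a cofibrant model for $S^m_{2N}$, and $y_N$ generates $\pi_{2N}$.
\end{lemm}

\begin{proof}
The first claim is clear for $N=1$. Since $\partial a_{N+1}=y_N$, the two claims for $N$ imply the first claim for $N+1$. So assume the first claim for $N$, and let $p$ be a prime dividing $m$. Modulo $p$, the differential preserves the sum of the indices of a word and raises its length by one. There is no generator with index $N+1$, so $y_N$ is not a boundary modulo $p$. Hence the class of $y_N$ in $\pi_{2N}\cong\Z/m$ is not divisible by any prime dividing $m$.
\end{proof}

\begin{prop}\label{prop:binomial}
Let $A$ be an $\bE_2$-DGA with even homology, and let $f\colon S^m_{2N}\to A$ be a map of DGAs. Then $f(y_N)$ is annihilated by $\binom{N+1}{i}$ for all $0<i<N+1$.
\end{prop}

\begin{proof}
Write $S=S^m_{2N}$, and let $\alpha$ be a central variable of degree $0$. Define an algebra map $\Delta\colon S\to S\otimes S\otimes\Z[\alpha]$ by
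\[ a(t)\longmapsto a(\alpha t)\otimes1+1\otimes a((1-\alpha)t). \]
The two summands anticommute, and $m\alpha t+m(1-\alpha)t=mt$. So $\Delta$ respects \eqref{eq:model}, and
\[ \Delta(y_N)=\alpha^{N+1}\,y_N\otimes1+(1-\alpha)^{N+1}\,1\otimes y_N. \]

Since $A$ is an $\bE_2$-DGA, its multiplication $A\otimes A\to A$ is a map of DGAs. Composing it with $f\otimes f$ and $\Delta$ gives a map $S\to A\otimes\Z[\alpha]$. The target has even homology, so by (S2) this map is homotopic to $f\otimes1$. Therefore
\[ \bigl(\alpha^{N+1}+(1-\alpha)^{N+1}-1\bigr)f(y_N)=0\qquad\text{in }(\pi_*A)[\alpha]. \]
The polynomial in brackets equals $-\sum_{0<i<N+1}\binom{N+1}i\alpha^i(1-\alpha)^{N+1-i}$. The polynomials $\alpha^i(1-\alpha)^{N+1-i}$, for $0\leq i\leq N+1$, form a $\Z$-basis of the polynomials of degree at most $N+1$. The claim follows.
\end{proof}

\subsection{A recognition principle}

\begin{prop}\label{prop:recognition}
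Let $N=nk$, and assume that $p$ divides neither $k$ nor the integer $c$. Up to quasi-isomorphism, there is at most one DGA $A$ with homology $\fp[x]$, $|x|=2n$, that receives a map $S^p_{2N}\to A$ sending $y_N$ to $cx^k$.
\end{prop}

\begin{proof}
Let $U$ be the free algebra on generators $a_i$ of degree $2i-1$, for $i\geq1$, and $X_j$ of degree $2n+2j$, for $j\geq0$. Put $a=\sum a_it^i$ and $X=\sum X_jt^j$, and define
\[ \partial a=pt+a^2-cX^kt^{N+1},\qquad\partial X=aX-Xa. \]
Then $\partial^2X=0$, because $\partial a-a^2$ commutes with $X$. Also $\partial^2a=0$, because $\partial(X^k)=aX^k-X^ka$. We will show that every $A$ as in the statement is quasi-isomorphic to $U$.

We first compute $\pi_*U$. Filter $U$ by the number of letters $X_j$ in a word. Passing to the associated graded removes the term $cX^kt^{N+1}$. Filter the result by the sum of the indices, which removes the term $pt$. Both filtrations are finite in each degree. What remains is the cobar construction on the coalgebra dual to $\Z[t]\otimes\Lambda(\varepsilon)$, where $\varepsilon$ is an exterior generator. Its homology is
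\[ \Ext_{\Z[t]\otimes\Lambda(\varepsilon)}(\Z,\Z)\cong\Lambda(a_1)\otimes\Z[X_0]. \]
Restoring the term $pt$ gives the differentials $a_1X_0^j\mapsto pX_0^j$, which leave $\fp[X_0]$. This is concentrated in even degrees, so there are no further differentials. Thus $\pi_*U=\fp[X_0]$.

It remains to construct a map $U\to A$ that sends $X_0$ to $x$. Choose a strict model for the given map $S^p_{2N}\to A$. It provides the images of $a_1,\dots,a_N$. Send $X_0$ to a cycle representing $x$. By hypothesis the image of $\partial a_{N+1}=y_N-cX_0^k$ is a boundary, so we can choose the image of $a_{N+1}$.

Now let $j\geq1$, and suppose that the map has been defined on $a_1,\dots,a_{N+j}$ and $X_0,\dots,X_{j-1}$. The image of $\partial X_j$ is then a well-defined cycle of odd degree, hence a boundary. So we can choose an image for $X_j$. The image of $\partial a_{N+1+j}$ is now a well-defined cycle of degree $2N+2j$. Adding a cycle $z$ to the image of $X_j$ changes its homology class by $-ckx^{k-1}[z]$. Multiplication by $ckx^{k-1}$ is a bijection $\pi_{2n+2j}A\to\pi_{2N+2j}A$. So we may arrange that this class vanishes, and then choose an image for $a_{N+1+j}$.
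\end{proof}

\subsection{Tate cohomology of Lubin--Tate groups}

\begin{prop}\label{prop:tate}
Let $N=p^l-1=nk$ with $l\geq1$, and let $c$ be an integer prime to $p$. There is an $\bE_\infty$-DGA $T$ with homology $\fp[x]$, $|x|=2n$, and a map of DGAs $S^p_{2N}\to T$ sending $y_N$ to $cx^k$.
\end{prop}

\begin{proof}
Put $\varpi=-p/c\in\Z_p$ and $f(z)=\varpi z+z^{N+1}$. By Lubin and Tate \cite{LT}, there is a unique formal group law $F$ over $W(\mathbb{F}_{p^l})$ having $f$ as an endomorphism. By uniqueness, $F$ has coefficients in $\Z_p$, and it satisfies $F(\zeta z_1,\zeta z_2)=\zeta F(z_1,z_2)$ whenever $\zeta^N=1$. The kernel of $f$ is represented by
\[ H=\Z_p[z]/f(z). \]
This is a commutative and cocommutative Hopf algebra, finite and free over $\Z_p$. It is $\Z/n$-graded, with $z$ of weight $1$.

The bounded derived $\infty$-category of finitely generated $\Z/n$-graded $H$-modules is $\Z$-linear and symmetric monoidal under $\otimes_{\Z_p}$. The perfect complexes form a tensor ideal, so the Verdier quotient by them is again symmetric monoidal \cite[Theorem I.3.6]{NS}. The endomorphisms of the unit $\Z_p$ in this quotient form an $\bE_\infty$-DGA. Let $T$ be its connective cover.

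By Buchweitz's theorem \cite{Buc}, these endomorphisms are modelled by the DGA $\End_H(P)$ of weight-preserving endomorphisms of a complete resolution $P$ of $\Z_p$. To see that this holds at the level of DGAs, consider the quotient of all complexes of finitely generated projectives by those that vanish in large homological degrees. The Verdier quotient above embeds fully faithfully in it, and $P$ is left orthogonal to the complexes being killed.

Take $P_i=Hb_i$ for $i\in\Z$, where $b_{2i-1}$ and $b_{2i}$ have weight $i$. Define $H$-linear operators by
\[ \sigma b_i=b_{i+2},\qquad \theta b_{2i+1}=b_{2i},\quad\theta b_{2i}=0,\qquad\theta'b_{2i}=b_{2i+1},\quad\theta'b_{2i+1}=0. \]
The operators $\sigma,\theta,\theta'$ have weights $1,-1,1$. The operator $\sigma$ commutes with the other two, which square to zero and satisfy $\theta\theta'+\theta'\theta=1$. The differential of $P$ is
\[ \delta=z\theta+(\varpi+z^N)\sigma^{-1}\theta'. \]
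In the complex of all $H$-linear maps $P\to\Z_p$, the differentials are alternately $0$ and $\varpi$. Its homology is thus a copy of $\fp$ in each degree $2i$, represented by $\sigma^i$ and of weight $i$. Passing to weight zero gives $\pi_*\End_H(P)=\fp[\sigma^{\pm n}]$. So $\pi_*T=\fp[x]$ with $x=\sigma^n$.

To construct the map from $S^p_{2N}$, we deform $\delta$. Put $s=-c\,\sigma t$, which has degree $0$ and weight $1$, and let
\[ D=(z-s)\theta+\frac{f(z)-f(s)}{z-s}\,\sigma^{-1}\theta'. \]
This is a polynomial in $t$ with constant term $\delta$. Its coefficients preserve weight, since $n$ divides $N$. As $f(z)=0$ in $H$, we have
\[ D^2=-f(s)\sigma^{-1}=-pt-(-c)^{N+1}\sigma^Nt^{N+1}. \]
Put $a(t)=\delta-D$. Then $D^2=-\partial a(t)+a(t)^2$, where $\partial$ is the differential of $\End_H(P)$. Hence
\[ \partial a(t)=pt+a(t)^2+(-c)^{N+1}\sigma^Nt^{N+1}. \]
By \eqref{eq:model}, the first $N$ coefficients of $a(t)$ define a map $S^p_{2N}\to\End_H(P)$. Comparing coefficients of $t^{N+1}$ shows that the class of $y_N$ is sent to $-(-c)^{p^l}\sigma^N=cx^k$. The source is connective, so the map lifts to $T$.
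\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmE}]
The greatest common divisor of the numbers $\binom{N+1}i$, for $0<i<N+1$, is $p$ if $N+1$ is a power of a prime $p$, and is $1$ otherwise.

Clearly (1) implies (2). A formal $A$ satisfies all three conditions, since $\fp[x_{2n}]$ is a strictly commutative DGA. So assume that $A$ is not formal, and let $2N$ be the least degree in which its truncation is not formal. By (S3), there is a map $S^p_{2N}\to A$ sending $y_N$ to $cx_{2n}^k$, where $N=nk$ and $p\nmid c$.

If (2) holds, Proposition~\ref{prop:binomial} shows that $p$ divides all of the binomial coefficients above. So $N+1$ is a power of $p$, which is (3). If (3) holds, then $k$ divides $p^l-1$ and is therefore prime to $p$. By Proposition~\ref{prop:recognition}, $A$ is quasi-isomorphic to the $\bE_\infty$-DGA $T$ of Proposition~\ref{prop:tate}. This gives (1).

For the last statement, apply (S3) to the identity of $S^p_{2p^l-2}$. It shows that this DGA satisfies (3), so it is an $\bE_\infty$-DGA. Conversely, suppose that $S^m_{2N}$ is an $\bE_2$-DGA. Proposition~\ref{prop:binomial}, applied to the identity, shows that $m$ divides the greatest common divisor above. Hence $m$ is a prime and $N+1$ is a power of $m$.
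\end{proof}

\end{document}
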